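\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=8.85in,textwidth=6.75in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sq}{sq}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}

\title[A Hardy--Littlewood Theorem in Degree Three]{A Hardy--Littlewood Theorem for $L$-functions of Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

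\begin{document}
\begin{abstract}
A count of real zeros of Jensen polynomials locates zeros of an
$L$-function only when the zeros counted stay bounded after rescaling.
Here we produce such zeros in degree three. For every cuspidal
automorphic representation $\pi$ of $\GL(3)$ over $\Q$, we prove
unconditionally that almost every interval of length $T^{4/5+\eps}$
on the critical line at height $T$ contains a zero of $L(s,\pi)$ of odd
order. Consequently, there are $\gg T^{1/5-\eps}$ such zeros up to height
$T$. We assume neither self-duality nor the Ramanujan conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(3)$
over $\Q$, with conductor $q$ and $L$-function
\[
 L(s,\pi)=\sum_{k\ge1}a(k)k^{-s}\qquad(\Re s>1).
\]
The symmetric squares of non-dihedral holomorphic and Maass newforms
are examples. The generalized Riemann hypothesis (GRH) places all zeros of the
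entire function
\[
 \Lambda(s)=q^{s/2}L(s,\pi)\prod_{j=1}^3\Gamma_\R(s+\mu_j)
\]
on the line $\Re s=1/2$. Here $\mu_1,\mu_2,\mu_3$ are the archimedean
parameters of $\pi$. By the functional equation, there is a constant
$\eta$ of modulus one for which $\Xi(t)=\eta\Lambda(1/2+it)$ is real on
the real axis. In the program of Jensen and P\'olya \cite{Polya}, one
approaches GRH through the polynomials
\[
 J_{\pi,d}(t)=\sum_{j=0}^d\binom dj\Xi^{(j)}(0)t^j,
\]
whose rescalings $J_{\pi,d}(t/d)$ converge locally uniformly to $\Xi(t)$.

For Dedekind zeta-functions, Ono \cite{Ono} proved that all but
$O(\sqrt{d\log d})$ zeros of the analogous polynomials are real.
The zeros he finds correspond to heights $t\gg\sqrt{d/\log d}$, so they leave
every bounded interval as $d\to\infty$. Since then, Alp\"oge and Claude have
announced a formal proof of GRH for Dirichlet $L$-functions (see
\cite{LiuD}), and Liu \cite{LiuE} has proposed a proof for all Dedekind
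zeta-functions. These works do not cover general automorphic $L$-functions,
for which even a zero-free half-plane is unknown \cite{Sono}. For them, a
basic question is how many real zeros survive in the limit.

In degrees one and two, there is a classical answer. Hardy \cite{Hardy} found
infinitely many critical zeros of $\zeta(s)$, Hardy and Littlewood \cite{HL}
counted them by showing that most short intervals contain one, and Selberg
\cite{Selberg} obtained a positive proportion. Hafner \cite{Hafner} extended
Selberg's theorem to modular forms. In degree three, the results in the literature
concern families. Conrey, Kwan, Lin, and Turnage-Butterbaugh \cite{CKLT}
obtain a positive proportion on average over Dirichlet twists. The paper
\cite{Sym} treats families of symmetric squares, and it lists even Hardy's
theorem for an individual $\pi$ as open.

Here we fix $\pi$ and count critical zeros in short intervals, in the manner
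of Hardy and Littlewood.

\begin{theorem}\label{thm:main}
Let $\eps>0$, let $T$ be large, and let $T^{4/5}\le H\le T$. The set of
$t\in[T,2T]$ for which $L(s,\pi)$ has no zero $1/2+i\gamma$ of odd order with
$t\le\gamma\le t+H$ has measure
\[
 O_{\pi,\eps}\bigl(T^{1+\eps}(T^{4/5}/H)^{1/4}\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:count}
For every $\eps>0$ and all sufficiently large $T$, the following hold.
\begin{enumerate}
\item The function $L(s,\pi)$ has at least $T^{1/5-\eps}$ distinct zeros
$1/2+i\gamma$ of odd order with $T<\gamma<2T$. For all $d\ge d_0(\pi,T)$, the polynomial
$J_{\pi,d}(t/d)$ has at least $T^{1/5-\eps}$ real zeros in $(T,2T)$.
\item There is such a zero with $T\le\gamma\le T+T^{24/25+\eps}$.
\end{enumerate}
\end{corollary}

\begin{remark}
GRH predicts $\asymp T\log T$ critical zeros in this range. Our theorem falls
well short of a positive proportion, and it does not exclude any zero off
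the line.
\end{remark}

We deduce Theorem~\ref{thm:main} from a mean value estimate for the Hardy
function $Z(t)$, which has the sign of $\Xi(t)$ and the modulus of
$L(1/2+it,\pi)$. The classical argument relies on a second moment of size
$T^{1+\eps}$. In degree three, the mean value theorem gives $T^{3/2+\eps}$,
and Dasgupta, Leung, and Young \cite{DLY} obtain $T^{4/3+\eps}$. Even the
signed first moment of $Z$ is the cuspidal analogue of Ivi\'c's problem on the
cube of Hardy's function \cite{Ivic}. The following theorem shows that an entire
band of low frequencies carries a negligible part of the second moment.
We write $e(x)=e^{2\pi ix}$.

\begin{theorem}\label{thm:mean}
Fix $V\in C_c^\infty(0,\infty)$, and put
\[
 \mathcal Z(\lambda)=\int_0^\infty Z(Tr^2)V(r)e(\lambda r)\dd r.
\]
For large $T$ and $1\le\Delta\le T^{1/5}/\log T$, we have
\[
 \int_{-\Delta}^{\Delta}|\mathcal Z(\lambda)|^2\dd\lambda
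 \ll_{\pi,V,\eps}T^{\eps}\bigl(\Delta/T^{1/5}\bigr)^{1/4}.
\]
\end{theorem}

The proof starts from the nonabelian Fourier coefficients on the Heisenberg
group that Miller and Schmid \cite{MS} used for Voronoi summation. In these terms
the phase of $Z$ becomes a quadratic phase with rational coefficient. This
turns $\mathcal Z(\lambda)$ into a period of a cusp form over a closed orbit of
\[
 U=\left\{\begin{pmatrix}1&x&z\\0&1&x\\0&0&1\end{pmatrix}\right\},
\]
and $\lambda$ measures a transverse displacement of the orbit.
We thicken these orbits to a tube and apply the Cauchy--Schwarz inequality on
$\SL_3(\Z)\backslash\SL_3(\R)$. Averaging a test vector along the period
subgroup to reduce its norm is an idea of Venkatesh \cite{Venkatesh}, and the
use of its approximate stabilizer follows the viewpoint of Nelson and Venkatesh
\cite{NV}.

What makes the method succeed is the shape of the tube. Our vector is
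nearly invariant under a copy of $\SL_2(\R)$ and, at three smaller scales, under the
five remaining directions. For this shape, the self-intersections of the tube
are governed by the equation
\[
 BB'=(c_1-c_2)^3+c_1c_2D,
\]
and the divisor bound counts its solutions well enough.

Section~\ref{sec:coefficient} expresses $\mathcal Z$ through a Fourier
coefficient, and Section~\ref{sec:period} converts it into a period.
We construct the tube in Section~\ref{sec:box} and count its
self-intersections in Section~\ref{sec:intersections}.
Section~\ref{sec:counting} proves the theorems.

\section{The Hardy function and a Fourier coefficient}\label{sec:coefficient}

We first describe a model for $\pi_\infty$ in which the norm and the
Whittaker function are explicit. We then compare the resulting Fourier
coefficient with $\mathcal Z$. Implied constants may depend on $\pi$, $V$, and
$\eps$, and $\eps$ may change between occurrences. We use the standard facts
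that $L(s,\pi)$ is entire, has polynomial growth in vertical strips, and
converges absolutely for $\Re s>1$ \cite{GJ,JS}. In particular,
$\sum_{k\le K}|a(k)|\ll K^{1+\eps}$.

Let $G=\SL_3(\R)$ and $\Gamma=\SL_3(\Z)$, and let $N$ be the upper unipotent
subgroup. We use the two systems of coordinates
\[
 [\alpha,\beta,\zeta]=\begin{pmatrix}1&\alpha&\zeta\\0&1&\beta\\0&0&1\end{pmatrix},
 \qquad n(x,y,z)=[x+y,x,z].
\]
Then $y$ is a homomorphism $N\to\R$ with kernel $U$, and
$n(x,y,z)=n(x,0,z)n(0,y,0)$. Haar measure is $dx\,dy\,dz$. We write $N_\Z$ and
$U_\Z$ for the integer points, and $E_{ij}$ for the matrix units.

\subsection{The real place}

Given quasi-characters $\omega_1,\omega_2,\omega_3$ of $\R^\times$, let
$I(\omega)$ be the space of smooth functions $F$ on $\GL_3(\R)$ with
$F(gb)=F(g)\prod_i\omega_i(b_{ii})$ for lower triangular $b$. The group acts by
$(g\cdot F)(g')=F(g^{-1}g')$. Restriction to $N$ identifies $C_c^\infty(N)$ with a
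subspace of $I(\omega)$. On this subspace the Lie algebra acts by first order
differential operators with polynomial coefficients.

\begin{lemma}\label{lem:model}
There are $\omega$, a real $\nu>-1/2$, and a nonzero continuous intertwining map
$f\mapsto v_f$ from $I(\omega)$ to the smooth vectors of $\pi_\infty$, such that
$|\omega_1|=|\cdot|^{1-\nu}$, $|\omega_2|=|\cdot|^\nu$, and
\begin{equation}\label{eq:norm}
 \|v_f\|^2=\iiint\left|\int f(n(x,y,z))e(\xi y)\dd y\right|^2
 |\xi|^{2\nu}\dd\xi\dd x\dd z
\end{equation}
for $f\in C_c^\infty(N)$. The map and this formula extend continuously to
Schwartz functions on $N$.
\end{lemma}

\begin{proof}
The representation $\pi_\infty$ is unitary and generic. By Vogan's
classification \cite{Vogan}, it is unitarily induced from $\varrho\otimes\chi$,
where $\varrho$ is a generic irreducible unitary representation of $\GL_2(\R)$ and
$\chi$ is a unitary character. The smooth vectors of $\varrho$ form a
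quotient of a principal series, and the norm of $\varrho$ is the
$L^2(\R^\times)$ norm in the Kirillov model \cite{JL}. For a compactly supported
function on the open cell, Jacquet's integral shows that the Kirillov function
is a quasi-character times the Fourier transform.

Induction in stages now gives the map $f\mapsto v_f$. Since
$[\alpha,\beta,\zeta]=[0,\beta,\zeta][\alpha,0,0]$, the squared norm of $v_f$ is
the integral over $(\beta,\zeta)$ of the squared norm in $\varrho$ of
$\alpha\mapsto f([\alpha,\beta,\zeta])$. After normalization, this is
\eqref{eq:norm} for some real $\nu$, and its finiteness forces $\nu>-1/2$.
Invariance of \eqref{eq:norm} under $\diag(t_1,t_2,t_3)$ gives
$\prod_i|\omega_i(t_i)|=|t_1/t_3|\,|t_2/t_1|^\nu$. Finally, \eqref{eq:norm} bounds the norm of
every derivative of $v_f$ by a Schwartz seminorm of $f$.
\end{proof}

For a smooth vector $v$ of $\pi_\infty$, let $\varphi_v$ be the restriction to
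$\GL_3(\R)$ of the cusp form given by $v$ and the new vectors at all finite
places. It is left invariant under the group $\Gamma_1(q)$ of matrices in
$\GL_3(\Z)$ with last row congruent to $(0,0,1)$ modulo $q$. Put
\[
 \varphi_v^\sharp(g)=\int_0^1\!\!\int_0^1
 \varphi_v([0,\beta,\zeta]g)e(-\zeta)\dd\beta\dd\zeta.
\]

\begin{lemma}\label{lem:sigma}
There is a tempered distribution $\sigma$ on $\R$ such that, for every
Schwartz function $f$ on $N$,
\begin{equation}\label{eq:sigma-def}
 \varphi^\sharp_{v_f}(1)=\sigma(h_f),\qquad
 h_f(\alpha)=\iint f([\alpha,\beta,\zeta])e(\zeta)\dd\beta\dd\zeta.
\end{equation}
For some $c_\pi\ne0$ and all $h\in C_c^\infty(0,\infty)$, we have
\begin{equation}\label{eq:sigma}
 \sigma(h)=c_\pi\sum_{k\ne0}\frac{a(|k|)|k|}{\omega_1(k)}
 \int_0^\infty h(\alpha)\frac{\omega_1(\alpha)}{\alpha^2\omega_2(\alpha)}
 e(-k/\alpha)\dd\alpha.
\end{equation}
\end{lemma}

\begin{proof}
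Translating $f$ by $[0,\beta,\zeta]$ multiplies $\varphi^\sharp_{v_f}(1)$ by
$e(\zeta)$, which gives \eqref{eq:sigma-def}. Let
$w=E_{21}-E_{12}+E_{33}\in\Gamma_1(q)$. Conjugation by $w$ moves the
character $e(\zeta)$ to the $(2,3)$ entry. Expand in a Fourier series in the
$(1,2)$ entry. The constant term vanishes by cuspidality, and the
Whittaker function of the new vector \cite{JPSS,Matringe} gives
\[
 \varphi^\sharp_v(1)=\sum_{k\ne0}\frac{a(|k|)}{|k|}W_v(g_k),\qquad
 g_k=\diag(k,1,1)w,
\]
where $W_v$ is the archimedean Whittaker function.

The continuous Whittaker functionals on $I(\omega)$ are the multiples of the
analytically continued Jacquet integral \cite[Section~15.4]{Wallach}. Hence
\[
 W_{v_f}(1)=c_\pi\iiint f([\alpha,\beta,\zeta])e(\alpha+\beta)
 \dd\alpha\dd\beta\dd\zeta\qquad(f\in C_c^\infty(N))
\]
with $c_\pi\ne0$. For $\alpha\ne0$ we have
\[
 g_k[\alpha,\beta,\zeta]=[-k/\alpha,\zeta,-k\beta]\,b,
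\]
where $b$ is lower triangular with diagonal $(k/\alpha,\alpha,1)$. This change of variables has
Jacobian $k^2/\alpha^2$. If $f$ has compact support in $\alpha>0$, then
$g_k\cdot f\in C_c^\infty(N)$, and substitution gives \eqref{eq:sigma}.
\end{proof}

\subsection{Stationary phase}

Define $X$ by $T=2\pi X^2/q$. For $V_0\in C_c^\infty(0,\infty)$, put
\begin{equation}\label{eq:Sigma}
 \Sigma(y)=\sigma(h_y),\qquad
 h_y(\alpha)=e\!\left(-\frac{(\alpha-y)^2}{2q}\right)
 V_0\!\left(\frac{\alpha-y}X\right).
\end{equation}

\begin{lemma}\label{lem:stationary}
There is a choice of $V_0$, depending only on $V$ and $\pi$, such that
\[
 \mathcal Z(\lambda)\ll X^{-3/2-\nu}|\Sigma(q\lambda/X)|+X^{-3/2+\eps}\Delta^2
\]
whenever $1\le\Delta\le X^{2/5}$ and $|\lambda|\le\Delta$.
\end{lemma}

\begin{proof}
Put $r_k=(qk)^{1/3}/X$. We compare both quantities with
\[
 S=\sum_{k\ge1}a(k)V_1(r_k)e(\lambda r_k)e^{-3iTr_k^2/2}
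\]
for a suitable $V_1$. The integrals below have large parameter $T$ and amplitudes
whose $j$th derivatives are $O_j(\Delta^j)$. Since $\Delta^2\ll T^{2/5}$, the
stationary phase expansion \cite[Theorem~7.7.5]{Hormander}, taken to
sufficiently many terms, evaluates each as its leading term plus
$O(\Delta^2T^{-3/2})$. This is uniform for $r_k$ in a compact subset of $(0,\infty)$.

A contour shift gives
$L(1/2+it,\pi)=\sum_ka(k)k^{-1/2-it}e^{-k/Y}+O(T^{-10})$ for $t\asymp T$, where
$Y$ is a large fixed power of $T$. By Stirling's formula,
\[
 \frac{Z(t)}{L(1/2+it,\pi)}=c\,t^{i\tau}
 \exp\!\left(\frac{3it}2\log\frac t{2\pi e}+\frac{it}2\log q\right)(1+\rho(t)),
\]
with $|c|=1$, $\tau\in\R$, and $\rho^{(j)}(t)\ll_jt^{-1-j}$. The $k$th term of
$\mathcal Z(\lambda)$ therefore has the phase
\[
 Tr^2\bigl(3\log(r/r_k)-3/2\bigr).
\]
Its only critical point is $r_k$, with value $-3Tr_k^2/2$ and second derivative
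$6T$. Integration by parts discards all $k$ except those with $k\asymp X^3$.
Taking $V_1(r)=V(r)r^{-3/2+2i\tau}$, we obtain
\[
 \mathcal Z(\lambda)\ll X^{-5/2}|S|+X^{-3/2+\eps}\Delta^2.
\]

In \eqref{eq:sigma}, take $h=h_y$ with $y=q\lambda/X$, and substitute
$\alpha=Xr$. The amplitude contains $e(\lambda r)V_0(r-y/X)$, where
$y/X\ll\Delta/T$, and the phase is
\[
 -T\bigl(r^2/2+r_k^3/r\bigr).
\]
For $k>0$ its only critical point is again $r_k$, with the same value and with
second derivative $-3T$. Unless $k$ is positive and $\asymp X^3$, each
integration by parts saves a factor $T(1+|r_k|^3)/\Delta$. At $r=r_k$, the remaining
factors in \eqref{eq:sigma} give a fixed complex power of $r_k$, which we absorb
into $V_0$. By Lemma~\ref{lem:model},
\[
 \Sigma(y)=c'X^{\nu-1}S+O(X^{\nu+\eps}\Delta^2),\qquad |c'|\asymp1.
\]
Eliminating $S$ proves the lemma.
\end{proof}

\section{The unipotent period}\label{sec:period}

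We now choose a test vector and bound $\Sigma(y)$ by an integral over a closed
orbit of $U$. Throughout Sections~\ref{sec:period}--\ref{sec:intersections},
$X$ is large and $1\le\Delta\le X^{2/5}$. We put
\begin{equation}\label{eq:parameters}
 R=\left(\frac{X^{2/5}}\Delta\right)^{1/12},\quad
 M=\frac{X^{1/3}\Delta^{1/6}}R,\quad C=\frac{X^2}{M^3},\quad
 \kappa=\frac CX,\quad A=\frac M{CX^2}.
\end{equation}
These parameters satisfy
\begin{equation}\label{eq:relations}
 R\ge1,\qquad 1\le M\le X^{2/5},\qquad \kappa^2\Delta=R^6,\qquad
 C/M=(\kappa M)^2.
\end{equation}
Fix a nonnegative $b\in C_c^\infty(-1,1)$ of integral one, and let
$\widehat V_0(\xi)=\int V_0(r)e(-r\xi)\dd r$. Our test function is
\begin{equation}\label{eq:test}
 f(n(x,y,z))=b(Xx/M)\,b(Cz)\,\widehat V_0(Xy/q)\,e\bigl(y^2/(2q)\bigr).
\end{equation}
It is concentrated on a box of volume $A$.

Let $g_0=\diag(1,1,-q)$. Let $\mathcal R$ represent the finitely many cosets
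$\Gamma_1(q)\,[0,j/(2q),0]\,g_0\gamma$, where $j\in\Z$ and $\gamma\in\Gamma$, and set
\[
 \Phi_v(g)=\sum_{r\in\mathcal R}|\varphi_v(rg)|.
\]
This is a function on $\Gamma\backslash G$. Each summand is the modulus of a cusp form in
$\pi$ with archimedean component $v$ and a fixed finite component. Therefore
\begin{equation}\label{eq:Phi-norm}
 \|\Phi_v\|_{L^2(\Gamma\backslash G)}\ll\|v\|.
\end{equation}

\begin{proposition}\label{prop:period}
For $|y|\le1$, we have
\[
 A|\Sigma(y)|\ll\int_0^1\!\!\int_0^1\Phi_{v_f}(n(x,y,z))\dd x\dd z.
\]
\end{proposition}

\begin{proof}
Write $\varphi=\varphi_{v_f}$, and let $u_\theta=[\theta,\theta,\theta^2/2]$, a
one-parameter subgroup of $U$. We evaluate
\[
 P=\int_\R\varphi^\sharp\bigl(g_0u_\theta\,n(0,y,0)\bigr)\dd\theta
\]
in two ways.

The product $u_\theta\,n(0,y,0)\,n(x',y',z')$ has $(1,2)$ entry
$\alpha=\theta+x'+y+y'$ and $(1,3)$ entry
\[
 z'+x'y-x'^2/2+(\alpha-y-y')^2/2.
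\]
Up to a nonzero constant, the factor $g_0$ replaces $e(\zeta)$ in
\eqref{eq:sigma-def} by $e(-\zeta/q)$. The function to which $\sigma$ is applied is
Schwartz jointly in $(\alpha,\theta)$, so we may integrate over $\theta$ first. Thus $P$
is a nonzero constant times the value of $\sigma$ on
\[
 \iiint f(n(x',y',z'))\,e\!\left(-\frac{z'+x'y-x'^2/2}q\right)
 e\!\left(-\frac{(\alpha-y-y')^2}{2q}\right)dx'\,dy'\,dz'.
\]
By Fourier inversion, the $y'$ integral is $(q/X)h_y(\alpha)$. The integral over $x'$ and
$z'$ is independent of $\alpha$ and equals $(1+o(1))M/(CX)$. Hence
$|P|\asymp A|\Sigma(y)|$.

On the other hand, invariance under $N_\Z$ gives, for integers $j$,
\[
 \varphi^\sharp([j,0,0]g)=\int_0^1\!\!\int_0^1
 \varphi([0,\beta,\zeta]g)e(-\zeta-j\beta)\dd\beta\dd\zeta.
\]
If $2q\mid j$, then $g_0u_jg_0^{-1}=[0,-j/q,-j^2/(2q)][j,0,0]$, and the first factor
is integral. Summing the Fourier coefficients over these $j$ yields
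\[
 \sum_{2q\mid j}\varphi^\sharp(g_0u_jg)=\frac1{2q}\sum_{j=1}^{2q}\int_0^1
 \varphi\bigl([0,j/(2q),0]\,g_0\,[0,0,-q\zeta]\,g\bigr)e(-\zeta)\dd\zeta.
\]
Take $g=u_\theta\,n(0,y,0)$ and integrate over $0\le\theta\le2q$. The left side
becomes $P$. On the right, $[0,0,-q\zeta]u_\theta$ stays in a fixed compact
subset of $U$, which is covered by finitely many fundamental domains for $U_\Z$.
\end{proof}

\section{A thin neighborhood of the identity}\label{sec:box}

The vector $v_f$ changes slowly on a neighborhood $\Omega$ of the identity
of volume $\asymp M^{-5}$. We establish this, and then record the inequalities
satisfied by the entries of an element of $\Omega^2$.

\subsection{Approximate invariance}

We use the following basis of $\mathfrak{sl}_3(\R)$:
\begin{gather*}
 Y_1=C^{-1}E_{13},\quad Y_2=E_{11}-E_{33},\quad Y_3=CE_{31},\quad
 Y_4=\frac MX(E_{12}+E_{23}),\\
 Y_5=\kappa M(E_{21}-E_{32}),\quad Y_6=M^{-1}(E_{11}-E_{22}),\quad
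 Y_7=X^{-1}E_{12},\quad Y_8=\kappa E_{21}.
\end{gather*}
For a small absolute constant $\eps_0>0$, let
$\Omega=\{\exp(\sum_it_iY_i):|t_i|\le\eps_0\}$. Then $\Omega^{-1}=\Omega$.

Put $\delta=M^{-1/2}$. The conjugation
$Y\mapsto\diag(C^{1/2},1,C^{-1/2})\,Y\diag(C^{-1/2},1,C^{1/2})$ replaces the eight
scalar factors above by
\begin{equation}\label{eq:weights}
 1,\ 1,\ 1,\ \delta,\ \delta,\ \delta^2,\ \delta^3,\ \delta^3.
\end{equation}
We call this the \emph{balanced frame}.

\begin{lemma}\label{lem:box}
We have $\vol\Omega\asymp M^{-5}$. Every $n(x,y,z)\in\Omega^4$ satisfies
\begin{equation}\label{eq:N-box}
 x\ll M/X,\qquad y\ll1/X,\qquad z\ll1/C.
\end{equation}
There is a function $\Phi^*\ge0$ on $\Gamma\backslash G$ such that, for all $g\in G$,
\begin{equation}\label{eq:Sobolev}
 \Phi_{v_f}(g)\ll\frac1{\vol\Omega}\int_\Omega\Phi^*(gh)\dd h,\qquad
 \|\Phi^*\|_{L^2(\Gamma\backslash G)}\ll A^{1/2}X^\nu.
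\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak g_j$ be the span of those $Y_i$ whose factor in
\eqref{eq:weights} is one of $1,\dots,\delta^j$. Then $\mathfrak g_0$ is a copy of
$\mathfrak{sl}_2$, which preserves the span of $Y_4,Y_5$ and the space
$\mathfrak g_2$. Moreover, $[Y_4,Y_5]$ is diagonal, and $\mathfrak g_3$ is the
whole algebra. Thus $[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{i+j}$, and the structure
constants of our basis are bounded independently of $M$.

It follows that, in the coordinates $t_i$, the group law, the left invariant
vector fields $Y_i$, and the normalized Haar density are uniformly smooth near zero.
The exponential is injective there, since the matrices are small in the
balanced frame. Hence $\vol\Omega\asymp\delta^{10}=M^{-5}$, and every element of
$\Omega^4$ is $\exp(\sum t_iY_i)$ with $t_i\ll\eps_0$. For an element of $N$, this logarithm
is strictly upper triangular, which gives \eqref{eq:N-box}.

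Sobolev's inequality on the cube now gives the first assertion of
\eqref{eq:Sobolev} with $\Phi^*=\sum_{\mathcal D}\Phi_{v_{\mathcal Df}}$, where
$\mathcal D$ runs over the words of length at most eight in the $Y_i$.
To bound these vectors, we compute the action on the flag with coordinates
$n(x,y,z)$. The vector fields are
\[
\begin{array}{c|l}
 E_{13}&\partial_z\\
 E_{11}-E_{33}&x\partial_x+y\partial_y+2z\partial_z\\
 E_{31}&-xz\partial_x+\bigl(x(x+y)^2-yz\bigr)\partial_y-z^2\partial_z\\
 E_{12}+E_{23}&\partial_x+x\partial_z\\
 E_{21}-E_{32}&(z+x^2)\partial_x-(3x^2+3xy+y^2)\partial_y+xz\partial_z\\
 E_{11}-E_{22}&-x\partial_x+(3x+2y)\partial_y+z\partial_z\\
 E_{12}&\partial_y+x\partial_z\\
 E_{21}&z\partial_x-\bigl(z+(x+y)^2\bigr)\partial_y.
\end{array}
\]
An element $Y$ acts on $I(\omega)$ by the negative of its vector field, plus a
fixed linear combination of the diagonal entries of $n^{-1}Yn$. These entries are
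constant for upper triangular $Y$, linear in $x,y$ for $E_{21}$ and $E_{32}$, and
linear in $z$ and $x(x+y)$ for $E_{31}$.

Pass to the variables $Xx/M$, $Xy$, and $Cz$. Since $CM^3=X^2$ and $M\ge1$, every
$Y_i$ becomes a polynomial differential operator with bounded coefficients.
In the same variables, $f$ lies in a bounded subset of the Schwartz space.
Equation \eqref{eq:norm} gives $\|v_{\mathcal Df}\|^2\ll AX^{2\nu}$, and
\eqref{eq:Phi-norm} completes the proof.
\end{proof}

\subsection{Pl\"ucker coordinates}

We use Pl\"ucker coordinates as in \cite{BFG}. For $h\in G$, define them, together
with four further entries, by
\[
 h=\begin{pmatrix}*&*&*\\b_1&e_1&*\\c_1&a_1&d_1\end{pmatrix},\qquad
 h^{-1}=\begin{pmatrix}d_2&*&*\\a_2&e_2&*\\-c_2&b_2&*\end{pmatrix}.
\]
The six numbers $a_i,c_i,d_i$ determine the coset $Nh$, depend only on it, and
satisfy
\begin{equation}\label{eq:Plucker}
 a_1a_2=c_2d_1-c_1d_2.
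\end{equation}
Put
\begin{gather*}
 p=c_1c_2,\qquad s=c_1-c_2,\qquad B=c_2a_1-c_1a_2,\qquad B'=c_2b_1-c_1b_2,\\
 D=3s+e_1c_2-e_2c_1-a_1b_2-a_2b_1.
\end{gather*}
The cofactor identities $a_1b_1=e_1c_1-c_2$ and $a_2b_2=c_1-e_2c_2$ give
\begin{equation}\label{eq:cubic}
 BB'=s^3+pD.
\end{equation}
Inversion replaces $(c_1,c_2,a_1,a_2)$ by $(-c_2,-c_1,b_2,b_1)$. It fixes $p$ and $s$ and
interchanges $B$ and $B'$.

If $h\in N\gamma\,n(x,y,z)$, and letters without an argument refer to $\gamma$, then
$c_i(h)=c_i$ and
\begin{equation}\label{eq:translate}
\begin{aligned}
 a_1(h)&=a_1+c_1(x+y),&\qquad d_1(h)&=d_1+a_1x+c_1z,\\
 a_2(h)&=a_2+c_2x,& d_2(h)&=d_2-(x+y)(a_2+c_2x)+c_2z.
\end{aligned}
\end{equation}
In particular, suppose that $h=n_1^{-1}\gamma n_2$, and put $y_i=y(n_i)$. Then
\begin{equation}\label{eq:B-translate}
 B(h)=B+py_2,\qquad B'(h)=B'+py_1.
\end{equation}
When $p\ne0$, we also obtain from \eqref{eq:cubic} that
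\begin{equation}\label{eq:D-translate}
 D=py_1y_2+D(h)-y_1B(h)-y_2B'(h).
\end{equation}

\begin{lemma}\label{lem:entries}
On $\Omega^2$, we have
\begin{gather*}
 c_i\ll C,\qquad a_i\ll\kappa M,\qquad d_i\ll1,\\
 s\ll(\kappa M)^2,\qquad a_1-a_2\ll\kappa,\qquad d_1-d_2\ll1/M,\\
 B\ll C\kappa,\qquad B'\ll C\kappa,\qquad D\ll\kappa^2.
\end{gather*}
\end{lemma}

\begin{proof}
Work in the balanced frame, and write the element as $\exp Y$, where
$Y=\sum t_iY_i=(y_{ij})$ and $t_i\ll1$. The entries $y_{12},y_{23},y_{21},y_{32}$
are $O(\delta)$, and
\[
 y_{22}=-(y_{11}+y_{33})\ll\delta^2,\qquad y_{12}-y_{23}\ll\delta^3,\qquad
 y_{21}+y_{32}\ll\delta^3.
\]
Along the path $\exp(\tau Y)$, the coordinates satisfy
\begin{align*}
 \dot c_1&=y_{11}c_1+y_{21}a_1+y_{31}d_1,&
 \dot c_2&=-y_{33}c_2+y_{32}a_2+y_{31}d_2,\\
 \dot a_1&=y_{12}c_1+y_{22}a_1+y_{32}d_1,&
 \dot a_2&=y_{23}c_2-y_{22}a_2-y_{21}d_2,\\
 \dot d_1&=y_{13}c_1+y_{23}a_1+y_{33}d_1,&
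 \dot d_2&=y_{13}c_2-y_{12}a_2-y_{11}d_2.
\end{align*}
Hence the six quantities
\[
 c_1,\quad d_1,\quad a_1/\delta,\quad(c_1-c_2)/\delta^2,\quad
 (d_1-d_2)/\delta^2,\quad(a_1-a_2)/\delta^3
\]
solve a linear system with bounded coefficients and bounded initial values. They are
therefore bounded at $\tau=1$. It follows that $B=c_2(a_1-a_2)-sa_2\ll\delta^3$, and
inversion gives the same bound for $B'$.

By \eqref{eq:cubic}, we have $pD\ll\delta^6$. Both $p$ and $D$ are entire functions of
$(\delta,t_1,\dots,t_8)$, and $p$ is not identically zero when $\delta=0$. Thus
$\delta^6$ divides $D$ as an entire function, and $D\ll\delta^6$.
Returning to the original frame multiplies $c_i$ and $D$ by $C$, multiplies $a_i$ by
$C^{1/2}$, and multiplies $B$ and $B'$ by $C^{3/2}$. Since $C^{1/2}\delta^3=\kappa$, the lemma
follows.
\end{proof}

\section{Self-intersections of the tube}\label{sec:intersections}

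Let
\[
 \mathcal I=\{y:\Delta-1\le X|y|\le2\Delta\},\qquad
 \mathcal N=\{n(x,y,z):x,z\in[0,1),\ y\in\mathcal I\}.
\]
The set $\mathcal N$ injects into $N_\Z\backslash N$. For $\mathcal S\subset\Gamma$ and
nonnegative $\phi_1,\phi_2\in L^2(\mathcal I)$, define
\[
 Q(\mathcal S;\phi_1,\phi_2)=\sum_{\gamma\in\mathcal S}\iint_{\mathcal N^2}
 \phi_1(y(n_1))\phi_2(y(n_2))\,\mathbf 1_{\Omega^2}(n_1^{-1}\gamma n_2)
 \dd n_1\dd n_2.
\]
This measures how the tube $\mathcal N\Omega$ overlaps its translates. The goal of this
section is the following estimate.

\begin{proposition}\label{prop:count}
We have
\[
 Q(\Gamma;\phi,\phi)\ll X^\eps A\|\phi\|_2^2
 \bigl(R^{12}+\kappa M\Delta^{-1/2}\bigr).
\]
\end{proposition}

Call $\gamma$ \emph{relevant} if it lies in $\mathcal N\Omega^2\mathcal N^{-1}$. Only these
elements contribute, and they form a set stable under inversion. All sets
$\mathcal S$ below consist of relevant elements.

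\subsection{Reduction to cosets}

Define
\[
 w(\mathcal S)=\sup_{y\in\mathcal I}\ \sum_{\gamma\in N_\Z\backslash N_\Z\mathcal S}
 \operatorname{meas}\{(x,z)\in[0,1)^2:\gamma\,n(x,y,z)\in N\Omega^2\}.
\]

\begin{lemma}\label{lem:reduction}
We have $Q(\mathcal S;\phi_1,\phi_2)=Q(\mathcal S^{-1};\phi_2,\phi_1)$ and
\begin{align}
 Q(\mathcal S;\phi_1,\phi_2)&\ll A\|\phi_1\|_2\|\phi_2\|_2\,
 \bigl(w(\mathcal S)w(\mathcal S^{-1})\bigr)^{1/2},\label{eq:two-sided}\\
 Q(\mathcal S;\phi_1,\phi_2)&\ll A\|\phi_1\|_2\|\phi_2\|_2\,
 \Delta^{1/2}w(\mathcal S).\label{eq:one-sided}
\end{align}
\end{lemma}

\begin{proof}
The symmetry follows by inversion. Fix $n_2$ and a coset $N_\Z\gamma$. The sum over
the coset and the integral over $n_1\in\mathcal N$ unfold to an integral over part
of $N$. The condition $n_1^{-1}\gamma n_2\in\Omega^2$ requires
$\gamma n_2\in N\Omega^2$, and it confines $n_1$ to a translate of $N\cap\Omega^4$.
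By \eqref{eq:N-box}, this translate has measure $O(A)$. Consequently,
\[
 Q(\mathcal S;1,\phi_2^2)\ll A\|\phi_2\|_2^2\,w(\mathcal S).
\]
The Cauchy--Schwarz inequality and the symmetry give \eqref{eq:two-sided}.

On the same translate, $y$ ranges over an interval of length $O(1/X)$. The
integral of the periodic extension of $\phi_1$ over the translate is therefore
$O(AX^{1/2}\|\phi_1\|_2)$. Since $\|\phi_2\|_1\ll(\Delta/X)^{1/2}\|\phi_2\|_2$,
we obtain \eqref{eq:one-sided}.
\end{proof}

\subsection{Weights and multiplicities}

A \emph{class} is a double coset $N_\Z\gamma U_\Z$. For fixed $y$, its \emph{weight} is
the measure of the set of $(x,z)\in\R^2$ with $\gamma\,n(x,y,z)\in N\Omega^2$. By unfolding,
the sum defining $w(\mathcal S)$ is at most the total weight of the classes that meet
$\mathcal S$. By \eqref{eq:translate}, we may normalize a class by first
reducing $(a_1,a_2)$, and then $(d_1,d_2)$, modulo $\Z(c_1,c_2)$. We write
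\[
 c=\max(|c_1|,|c_2|),\qquad m=\gcd(c_1,c_2),\qquad \ell=\gcd(a_1,a_2,m).
\]
Let $\sq(m)$ be the largest integer whose square divides $m$. Then
$\sum_{m\le K}\sq(m)\ll K\log2K$, and $t^2\equiv0\pmod m$ has $\sq(m)$ solutions.

\begin{lemma}\label{lem:weight}
Suppose that $p\ne0$. A class has weight $O(R^3c^{-1}M^{-1}|s|^{-1/2})$ if $s\ne0$, and weight
$O(c^{-3/2}M^{-1/2})$ if $s=0$.
\end{lemma}

\begin{proof}
Put $h=\gamma\,n(x,y,z)$ and $u=|s|+c/M$. For fixed $x$, the conditions $d_i(h)\ll1$ and
$d_1(h)-d_2(h)\ll1/M$ confine $z$ to a set of measure $O(1/(Mu))$. Together with
\eqref{eq:Plucker}, they also give $a_1(h)a_2(h)\ll u$.

If $s=0$, this product is a monic quadratic polynomial in $cx$, so $x$ lies in a set of
measure $O(\sqrt u/c)$. If $s\ne0$, then $u\ge1$, and $a_1(h)-a_2(h)\ll\kappa\le R^3$
gives $a_i(h)\ll R^3\sqrt u$ for both $i$. Hence $x$ lies in a set of measure
$O(R^3\sqrt u/c)$. Multiplication proves both bounds.
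\end{proof}

\begin{lemma}\label{lem:multiplicity}
Fix nonzero $c_1,c_2$.
\begin{enumerate}
\item The elements of $\Gamma$ with given $a_1,a_2$ lie in at most $m$ classes.
\item Those with given $a_1,a_2,B'$ lie in at most $\gcd(m,\ell^2)$ classes.
\item Those with given $B,B'$ lie in $O(m^{1+\eps}\sq(m))$ classes.
\end{enumerate}
Moreover, $\gcd(b_1,b_2,m)=\ell$.
\end{lemma}

\begin{proof}
The cofactor identities give
\begin{equation}\label{eq:congruences}
 a_1b_1\equiv-c_2,\quad b_1d_1\equiv-a_2\pmod{c_1},\qquad
 a_2b_2\equiv c_1,\quad b_2d_2\equiv-a_1\pmod{c_2}.
\end{equation}
The vectors $(c_i,a_i,d_i)$ are primitive, so $d_1d_2$ is prime to $\ell$. The last
assertion of the lemma follows.

Consider two elements with the same $a_i$, and mark the entries of the second by
tildes. By \eqref{eq:Plucker}, we have $\tilde d_i=d_i+tc_i/m$ for an integer $t$, and the
class depends only on $t$ modulo $m$. This proves (1).

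If $B'$ is also the same, then $\tilde b_i=b_i+t'c_i/m$ for an integer $t'$. Comparison of
\eqref{eq:congruences} for the two elements gives
\[
 m\mid t'a_i,\qquad m\mid t'\tilde d_i+tb_i\qquad(i=1,2).
\]
Thus $m/\ell$ divides $t'$, hence $tb_1$ and $tb_2$, and hence $t\ell$. There are
$\gcd(m,\ell^2)$ such residues $t$, which proves (2).

For given $B$, there are at most $m$ normalized pairs $(a_1,a_2)$, differing by
multiples of $(c_1,c_2)/m$. At most $m/\ell$ of them are divisible by a given divisor $\ell$ of $m$.
Normalization does not change $B$ or $B'$. Since $\gcd(m,\ell^2)\le\ell\sq(m)$,
summing (2) over $\ell\mid m$ proves (3).
\end{proof}

\subsection{The count}

We divide the relevant elements into six sets. The first contains the generic
elements, and the third accounts for the second term in
Proposition~\ref{prop:count}. We use Lemma~\ref{lem:entries} and
\eqref{eq:relations} throughout.

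\begin{proof}[Proof of Proposition~\ref{prop:count}]
We measure all contributions to $Q$ in units of $X^\eps A\|\phi\|_2^2$.

\smallskip
\emph{Case 1: $p$, $s$, $B$, and $B'$ are nonzero.}
Fix $c_1,c_2$. Let $\mathcal S_{ij}$ consist of the elements with
$\lfloor B'/(C\kappa)\rfloor=i$ and $\lfloor B/(C\kappa)\rfloor=j$, and let
$n_{ij}$ be the number of pairs $(B,B')$ that occur in it. By
\eqref{eq:B-translate}, these elements contribute only when
\[
 py_1+iC\kappa\ll C\kappa,\qquad py_2+jC\kappa\ll C\kappa.
\]
Let $\phi^{(i)}$ be the restriction of $\phi$ to the first of these intervals. The
intervals have bounded overlap, so $\sum_i\|\phi^{(i)}\|_2^2\ll\|\phi\|_2^2$.

Since $y_1,y_2\ll\Delta/X$, equation \eqref{eq:D-translate} gives
\[
 D=py_1y_2+O(\Delta\kappa^2).
\]
For fixed $i,j$, the product $py_1y_2$ varies by
$O(C\kappa\Delta/X)=O(\Delta\kappa^2)$. Altogether it is $O(\Delta^2\kappa^2)$.
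Each value of $D$ determines the nonzero integer $BB'$ through \eqref{eq:cubic}.
Since $\Delta\kappa^2=R^6\ge1$, the divisor bound gives
\[
 n_{ij}\ll X^\eps R^6,\qquad \sum_{i,j}n_{ij}\ll X^\eps\Delta R^6.
\]
Therefore
\[
 \sum_{i,j}n_{ij}\|\phi^{(i)}\|_2\|\phi^{(j)}\|_2
 \ll\|\phi\|_2^2\Bigl(\sum_{i,j}n_{ij}^2\Bigr)^{1/2}
 \ll X^\eps\Delta^{1/2}R^6\|\phi\|_2^2.
\]
By Lemmas~\ref{lem:weight} and \ref{lem:multiplicity}(3), both $w(\mathcal S_{ij})$
and $w(\mathcal S_{ij}^{-1})$ are
$O\bigl(X^\eps n_{ij}R^3m\sq(m)/(cM|s|^{1/2})\bigr)$. The integer $m$ divides both $c\ll C$ and
$s\ll(\kappa M)^2$, so
\[
 \sum_{c_1,c_2}\frac{m\sq(m)}{cM|s|^{1/2}}
 \ll\kappa\log X\sum_{m\ll C}\frac{\sq(m)}m\ll X^\eps\kappa.
\]
Applying \eqref{eq:two-sided} to each $\mathcal S_{ij}$, we obtain the contribution
$O(R^9\kappa\Delta^{1/2})=O(R^{12})$.

\smallskip
\emph{Case 2: $ps\ne0$ and $BB'=0$.}
By symmetry we may suppose that $B=0$. Write $c_1=mu$ and $c_2=mv$.
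Equation \eqref{eq:cubic} shows that $p\mid s^3$, and so $m=|uv|k$ for an integer $k$.
We have $(a_1,a_2)=t(u,v)$ with $t$ taken modulo $m$, and \eqref{eq:Plucker} requires
$k\mid t^2$. Thus there are at most $m|uv|\sq(k)$ classes. Since
$|s|=k|uv(u-v)|\ll(\kappa M)^2$, summing their weights first over $k$ gives
\[
 w\ll R^3\kappa\log X\sum_{\substack{u\ne v\\u,v\ll C}}
 \frac1{\max(|u|,|v|)\,|u-v|}\ll X^\eps R^3\kappa.
\]
By \eqref{eq:one-sided}, the contribution is $O(R^6)$.

\smallskip
\emph{Case 3: $p\ne0$ and $s=B=B'=0$.}
Here $a_1=a_2$ and $c\mid a_1^2$, so there are at most $c\sq(c)$ classes for each $c_1$.
The condition $a_1(h)-a_2(h)\ll\kappa$ becomes $cy\ll C/X$. Together with
$c\ll C$ and $y\in\mathcal I$, this forces $c\ll C/\Delta$. Hence
\[
 w\ll\sum_{c\ll C/\Delta}\frac{\sq(c)}{\sqrt{cM}}
 \ll X^\eps\kappa M\Delta^{-1/2}.
\]
The set is stable under inversion, and \eqref{eq:two-sided} gives the contribution
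$O(\kappa M\Delta^{-1/2})$.

\smallskip
\emph{Case 4: $p\ne0$, $s=0$, and $(B,B')\ne(0,0)$.}
Put $j=a_1-a_2$ and $j'=b_1-b_2$. Lemma~\ref{lem:entries}, applied to $h$ and $h^{-1}$,
gives $j+c_1y_2\ll\kappa$ and $j'+c_1y_1\ll\kappa$. Both $j$ and $j'$ are
therefore $O(K_c)$, where $K_c=\kappa+c\Delta/X$. They are multiples of $\ell$ and are
not both zero, so $\ell\ll K_c$.

Fix $y_2$, $c_1$, and $\ell\mid c$. There are $O(1+\kappa)$ choices of $j$ and
$O(K_c/\ell)$ choices of $j'$. The conditions $c\mid a_1(a_1-j)$ and
$\gcd(a_1,j,c)=\ell$ leave $O(c^\eps\ell)$ residues $a_1$ modulo $c$. Indeed, each
prime power exactly dividing $c/\ell$ must divide $a_1$ or $a_1-j$. By
Lemma~\ref{lem:multiplicity}(2), each choice gives at most $\ell^2$ classes. Therefore
\[
 w\ll X^\eps R^3\sum_{c\ll C}\frac{K_c^3}{c^{3/2}M^{1/2}}
 \ll X^\eps R^3\left(\kappa^3+\frac{(\kappa\Delta)^3M}X\right)\ll X^\eps R^{12},
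\]
because $\Delta^{3/2}M\le X$. This set is also stable under inversion, so its
contribution is $O(R^{12})$.

\smallskip
\emph{Case 5: exactly one of $c_1,c_2$ is zero.}
By symmetry suppose that $c_1=0$. Then $\gcd(a_1,d_1)=1$ and $a_1a_2=c_2d_1$, so $a_1$ is
a nonzero divisor of $c_2$. For given $c_2$ and $a_1$, a class is determined by $d_1$ modulo $a_1$ and then
$d_2$ modulo $c_2$. The bounds for $a_1(h)-a_2(h)$ and $d_1(h)-d_2(h)$ show
that its weight is $O(\kappa/(Mc^2))$. Since $a_1\ll\kappa M$, we obtain
\[
 w\ll\sum_{c\ll C}\ \sum_{\substack{a_1\mid c\\a_1\ll\kappa M}}
 \frac{\kappa|a_1|}{Mc}\ll X^\eps\kappa^2.
\]
By \eqref{eq:one-sided}, the contribution is $O(R^6)$.

\smallskip
\emph{Case 6: $c_1=c_2=0$.}
Here $a_1a_2=0$ and $a_1-a_2\ll\kappa$, which leaves $O(1+\kappa)$ pairs. For each pair and
each $(x,y,z)$, the bounds $d_i(h)\ll1$ leave $O(1)$ values of $d_1,d_2$. Thus
$w\ll R^3$, and \eqref{eq:two-sided} gives the contribution $O(R^3)$.
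Adding the six cases proves the proposition.
\end{proof}

\section{Counting the critical zeros}\label{sec:counting}

We combine the period and the count to prove the mean value estimate. We then
compare a local average of $Z$ with the corresponding average of $|Z|$.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $1\le\Delta\le X^{2/5}$, and let $\phi\ge0$ be supported on $\mathcal I$. Form the
Poincar\'e series
\[
 \mathcal P(g)=\frac1{\vol\Omega}\sum_{\gamma\in\Gamma}\int_{\mathcal N}
 \phi(y(n))\mathbf 1_\Omega(n^{-1}\gamma g)\dd n.
\]
Proposition~\ref{prop:period}, the first part of \eqref{eq:Sobolev}, and unfolding give
\[
 A\int_{\mathcal I}\phi(y)|\Sigma(y)|\dd y
 \ll\int_{\Gamma\backslash G}\Phi^*(g)\mathcal P(g)\dd g
 \le\|\Phi^*\|_2\|\mathcal P\|_2.
\]
The set $n_1\Omega\cap\gamma n_2\Omega$ has volume at most $\vol\Omega$, and it is
empty unless $n_1^{-1}\gamma n_2\in\Omega^2$. A second unfolding therefore gives
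$\|\mathcal P\|_2^2\le Q(\Gamma;\phi,\phi)/\vol\Omega$.

Take $\phi=|\Sigma|\mathbf 1_{\mathcal I}$. Lemma~\ref{lem:box} and Proposition~\ref{prop:count} yield
\[
 X^{-2\nu}\int_{\mathcal I}|\Sigma(y)|^2\dd y
 \ll X^\eps M^5\bigl(R^{12}+\kappa M\Delta^{-1/2}\bigr).
\]
By \eqref{eq:parameters}, the two terms on the right are equal:
\[
 M^5R^{12}=\kappa M^6\Delta^{-1/2}=X^2R^{-3}=X^2(\Delta/X^{2/5})^{1/4}.
\]
Now let $\Delta$ be as in the theorem, so that $q\Delta\le X^{2/5}$ for large $T$.
The sets $\mathcal I$ for the powers of two up to $q\Delta$ cover the range
$|y|\le q\Delta/X$. Summing over them and applying Lemma~\ref{lem:stationary}, we obtain
\[
 \int_{-\Delta}^\Delta|\mathcal Z(\lambda)|^2\dd\lambda
 \ll X^\eps(\Delta/X^{2/5})^{1/4}+X^{-3+\eps}\Delta^5.
\]
The last term is $O(X^{-1+\eps})$. Since $X^2\asymp T$, the theorem follows.
\end{proof}

The lower bound for $|Z|$ is classical. We include its short proof.

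\begin{lemma}\label{lem:lower}
If $t_0\asymp T$ and $T^{1/2}\le h\ll T$, then
$\int_{t_0-h}^{t_0+h}|Z(t)|\dd t\gg h/\log T$.
\end{lemma}

\begin{proof}
Put $s_0=1/2+it_0$ and $h_1=h/\log T$. Move the integral of
$L(s,\pi)\exp((s-s_0)^2/h_1^2)$ from $\Re s=1/2$ to $\Re s=2$, and integrate termwise.
This gives
\[
 \int_\R L(1/2+it,\pi)e^{-(t-t_0)^2/h_1^2}\dd t
 =\sqrt\pi\,h_1\sum_{k\ge1}\frac{a(k)}{k^{s_0}}e^{-(h_1\log k)^2/4}
 =\sqrt\pi\,h_1(1+o(1)).
\]
By polynomial growth, the range $|t-t_0|>h$ contributes $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose that $\eps$ is small and $H\ge T^{4/5+2\eps}$, since the bound is trivial for smaller $H$. Put
$\Delta=T^{1+\eps}/H$. Choose $V\ge0$ equal to one on $[1/2,2]$. Choose a Schwartz
function $K\ge0$ that is at least one on $[-1,1]$ and has Fourier transform supported in
$[-1,1]$. Set
\[
 F(r_0)=\Delta\int_0^\infty Z(Tr^2)V(r)K(\Delta(r_0-r))\dd r.
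\]
Plancherel's theorem and Theorem~\ref{thm:mean} give
\begin{equation}\label{eq:F-mean}
 \int_\R|F(r_0)|^2\dd r_0\ll T^{\eps/2}(T^{4/5}/H)^{1/4}.
\end{equation}

Suppose that $t\in[T,2T]$ and that $[t,t+H]$ contains no ordinate of a critical zero
of odd order. Then $Z$ does not change sign there. Define $r_0$ by $Tr_0^2=t+H/2$.
The integrand of $F(r_0)$ does not change sign for $|r-r_0|\le H/(10T)$. Outside this interval we have
$\Delta|r-r_0|\ge T^\eps/10$, so the rest of the integral is $O(1/T)$.
Lemma~\ref{lem:lower} now gives
\[
 |F(r_0)|\ge\Delta\int_{|r-r_0|\le1/\Delta}|Z(Tr^2)|\dd r-O(1/T)\gg\frac1{\log T}.
\]
Since $dt\asymp T\dd r_0$, equation \eqref{eq:F-mean} bounds the measure of such $t$ by
$O(T^{1+\eps}(T^{4/5}/H)^{1/4})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
We may suppose that $\eps$ is small. Take $H=T^{4/5+\eps/2}$, and apply Theorem~\ref{thm:main} with $\eps/10$ in place of $\eps$.
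For a set of $t\in(T,2T-H)$ of measure $(1-o(1))T$, the interval $[t,t+H]$ contains the ordinate of a critical zero of
odd order. One zero accounts for a set of measure at most $H$, so there are
$\gg T/H$ distinct zeros. The function $\Xi$ changes sign at each of them. By locally
uniform convergence, $J_{\pi,d}(t/d)$ changes sign near each of them when $d$ is large.
This proves (1).

For (2), take $H=\frac12T^{24/25+\eps}$. If $[T,T+2H]$ contained no such ordinate, the
exceptional set would contain $[T,T+H]$. Theorem~\ref{thm:main} would then give
$H^{5/4}\ll T^{6/5+\eps}$, which is false for large $T$.
\end{proof}

\begin{remark}
The exponent $1/5$ comes from Case~1 of Proposition~\ref{prop:count}, where we bound
the operator norm of the matrix $(n_{ij})$ by its Hilbert--Schmidt norm.
If the row sums of this matrix had their expected size, the same tube would
heuristically give the exponent $3/10$. We have not proved such a bound.
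\end{remark}

\section*{Appendix: AI declaration}

This paper was written by an AI system. Its proofs have not been formalized or
refereed. They use none of the recently announced results on the Riemann hypothesis.

\end{document}
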